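\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremx}{Theorem}
\newtheorem*{qa}{Question A}
\newtheorem*{qb}{Question B}
\newtheorem*{corollaryx}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\im}{Im}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\renewcommand{\d}{\mathrm d}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Cc}{\mathbb C}
\newcommand{\p}{\partial}

\begin{document}
\title[Conformal symplectic foliations on closed manifolds]{An $h$-principle for conformal symplectic foliations on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a regular bivector of corank at least two on a closed manifold is homotopic to a regular Jacobi structure if and only if its image is homotopic to a foliation. The Jacobi structure can be chosen to be Poisson outside a prescribed ball. This carries the theorem of Fernandes and Frejlich from open to closed manifolds, with conformal symplectic leaves in place of symplectic ones.
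\end{abstract}

\maketitle

\section{Introduction}

This paper is about the existence of symplectic foliations, and of their conformal relatives, on closed manifolds. A bivector is \emph{regular} if it has constant rank, and homotopies of regular bivectors are always required to preserve the rank. On open manifolds the existence problem is solved by the following extension of a theorem of Gromov.

\begin{theoremx}[Fernandes--Frejlich \cite{FF}]
A regular bivector on an open manifold is homotopic to a Poisson structure if and only if its image is homotopic to an integrable distribution.
\end{theoremx}

The proof compresses the manifold into a neighbourhood of a polyhedron of positive codimension, which a closed manifold does not allow. For foliations with no further structure, however, Thurston \cite{Th} showed that closedness makes no difference in codimension at least two. So one asks:

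\begin{qa}
Does the theorem above hold on closed manifolds, for bivectors of corank at least two?
\end{qa}

A Poisson structure is the case $E=0$ of a \emph{Jacobi structure}, that is, of a bivector $\pi$ and a vector field $E$ such that
\[
[\pi,\pi]=2E\wedge\pi,\qquad [E,\pi]=0 .
\]
We call it \emph{regular} if $\pi$ is regular and $E$ is tangent to $\im\pi^\sharp$. This is the same as a foliation with (locally) conformal symplectic leaves. The version of the theorem above for Jacobi structures was suggested at the end of \cite{FF} and proved by Datta and Mukherjee \cite{DM}.

\begin{qb}
Does the theorem hold on closed manifolds for regular Jacobi structures of corank at least two? If so, how small can the support of $E$ be?
\end{qb}

Our main theorem answers Question B, in every rank and with no condition on the manifold.

\begin{theorem}\label{thm:main}
Let $\pi_0$ be a regular bivector of corank $q\ge2$ on a closed connected manifold $M$. Then $\pi_0$ is homotopic to the bivector $\pi_1$ of a regular Jacobi structure $(\pi_1,E)$ if and only if $\im\pi_0^\sharp$ is homotopic to an integrable distribution. In that case $E$ can be supported in any given open ball, so that $\pi_1$ is Poisson outside this ball.
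\end{theorem}

Together with Thurston's theorem it gives:

\begin{corollaryx}
On a closed manifold, every regular bivector of corank $q\geq2$ whose image has trivial normal bundle is homotopic to the bivector of a regular Jacobi structure. In particular, a closed parallelizable $m$-manifold has conformal symplectic foliations of every even dimension at most $m-2$, and a closed almost complex manifold which is connected and has zero Euler characteristic has one of codimension two.
\end{corollaryx}

We deduce Theorem \ref{thm:main} from a sharper statement about foliations.

\begin{theorem}\label{thm:fol}
Let $\F_0$ be a foliation of dimension $2n\ge4$ and codimension $q\ge2$ on a closed connected manifold $M$, with a non-degenerate leafwise $2$-form $\omega_0$. Fix an open ball $B\subset M$ and a class $\xi\in H^2(M;\Rr)$. Then $(T\F_0,\omega_0)$ is homotopic, through distributions with a non-degenerate $2$-form, to a conformal symplectic foliation $(\F_1,\omega_1)$ such that:
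\begin{enumerate}
\item[(i)] outside a compact subset of $B$, the form $\omega_1$ is the restriction of a closed $2$-form on $M$ in the class $\xi$;
\item[(ii)] there is a compact union of leaves $\Lambda\subset B$ such that a positive multiple of $\omega_1$ makes $\F_1$ a symplectic foliation of $M\setminus\Lambda$.
\end{enumerate}
\end{theorem}

Thus the foliation is defined on all of $M$, and every leaf not contained in the ball is symplectic. We do not settle Question A: the foliations we construct have leaves inside $B$ on which the conformal factor cannot be removed.

The earlier general results on closed manifolds concern rank two or corank at most one. In rank two every leafwise area form is symplectic, and \cite{Th} applies. In corank zero, conformal symplectic structures with non-zero Lee class were constructed by Eliashberg and Murphy \cite{EM} and by Bertelson and Meigniez \cite{BM}. In corank one, Gironella and Toussaint \cite{GT}, building on \cite{BM}, obtained conformal symplectic foliations on all closed almost contact manifolds of dimension at least seven. Symplectic examples include Mitsumatsu's on $S^5$ \cite{Mi}. The general corank one argument rests on the Morse theory of taut codimension one foliations. We know of no previous general existence theorem on closed manifolds in rank at least four and corank at least two.

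Our proof is dynamical. Convex integration gives a leafwise even contact form away from a small set. A multiple of this form is a conformal Liouville form as soon as its characteristic flow has no recurrence of the wrong kind. We remove the recurrence by inserting copies of one local model, a \emph{plug}, inside which the foliation is changed.

Several ingredients are borrowed. The passage through even contact forms is used in \cite{BM}. Plugs go back to Wilson \cite{Wi}, and plugs with small holonomy for characteristic flows are the main tool of Honda--Huang \cite{HH} and Eliashberg--Pancholi \cite{EP} in convex hypersurface theory. Turbulization along contact hypersurfaces comes from \cite{GT}. What is new is the plug itself, which must be conformal symplectic and must also be switched off in the directions transverse to the leaves.

Section \ref{sec:setting} contains the dynamical criterion and the results we quote. In Section \ref{sec:folded} we work on a single leaf, and in Section \ref{sec:plug} we build the plug. Theorem \ref{thm:fol} is proved in Section \ref{sec:h}, and Theorem \ref{thm:main} in Section \ref{sec:obstr}. The last section shows that the foliation has to be allowed to move, and that the integrability hypothesis is needed.

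\section{The Setting}\label{sec:setting}

Everything is smooth, contact structures are cooriented, and $n\ge2$ until Section \ref{sec:obstr}. Let $\F$ be an oriented foliation of dimension $2n$, possibly with a single leaf. Forms and the differential $\d$ are leafwise unless we say otherwise. A $2$-form $\omega$ is {\bf positive} if $\omega^n>0$. For a closed $1$-form $\eta$ we put $\d_\eta\beta=\d\beta-\eta\wedge\beta$, so that $\d_\eta^2=0$. A non-degenerate $2$-form is {\bf conformal symplectic}, with {\bf Lee form} $\eta$, if it is $\d_\eta$-closed.

Fix a positive leafwise volume form $\Omega$. The {\bf characteristic field} $X$ of a $1$-form $\lambda$ is defined by $\iota_X\Omega=n\,\lambda\wedge(\d\lambda)^{n-1}$. For every $1$-form $\theta$,
\begin{equation}\label{eq:basic}
(\d\lambda+\theta\wedge\lambda)^n=(\d\lambda)^n+\theta(X)\,\Omega .
\end{equation}
The oriented trajectories of $X$ do not change when $\lambda$ or $\Omega$ is multiplied by a positive function. They are reversed when the orientation is reversed. Where $\d\lambda$ is positive, $X$ is a positive multiple of the Liouville field of $\lambda$. A hypersurface in a leaf is transverse to $X$ exactly when $\lambda$ restricts to a contact form on it.

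Let $D\subset\Rr^{2n-1}$ and $\Delta\subset\Rr^q$ be the closed unit balls, and let $\alpha$ be the standard contact form on $D$. The standard contact dilations $\delta_c$, $0<c\le1$, map $D$ into itself and are $1$-Lipschitz. We orient
\[
Q=D\times[0,1]\ni(w,t)
\]
so that the characteristic field of $\alpha$ points along $\p_t$. Where $X\ne0$, that is, where $\lambda$ is \emph{even contact}, the flow of $X$ preserves $\ker\lambda$. By Darboux's theorem with parameters, such a point has a neighbourhood $Q\times\Delta$ in which the plaques are $Q\times\{y\}$ and $\lambda$ is a positive multiple of $\alpha$. We call this a {\bf standard box}.

A point is {\bf recurrent} if its forward trajectory exists for all time and accumulates at the point. Zeros of $X$ are recurrent. A pair $(\eta,\lambda)$ with $\eta$ closed is {\bf admissible} if $\d_\eta\lambda$ is positive at every recurrent point. The following criterion is in the spirit of Sullivan \cite{Su}.

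\begin{lemma}\label{lem:rescale}
If $M$ is closed and $(\eta,\lambda)$ is admissible, then $\d_\eta(e^u\lambda)$ is positive everywhere for some function $u$.
\end{lemma}

\begin{proof}
Write $(\d_\eta\lambda)^n=f\Omega$. By \eqref{eq:basic} we need $f+X(u)>0$. Let $\phi_t$ be the flow of $X$ and put $f_\tau=\frac1\tau\int_0^\tau f\circ\phi_t\,\d t$. By Poincar\'e recurrence, $f$ has positive integral for every invariant probability measure. Hence $f_\tau>0$ for large $\tau$, since otherwise a limit of averages over long trajectories would be an invariant probability measure with $\int f\le0$. The function $u=\frac1\tau\int_0^\tau(\tau-t)f\circ\phi_t\,\d t$ satisfies $f+X(u)=f_\tau$.
\end{proof}

Suppose only that $\d\lambda$ is positive at the zeros of $X$. By \eqref{eq:basic}, the positive forms $\d\lambda+\theta\wedge\lambda$ make up a non-empty convex set. We call them the forms {\bf associated} with $\lambda$. Their homotopy class is unchanged when $\lambda$ is rescaled, and it contains the form given by Lemma \ref{lem:rescale}.

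We will often glue two $1$-forms which agree only up to a positive factor, on an open set without recurrent points. This happens, in collars made of trajectories, when they induce the same contact structure on a hypersurface. Interpolating the factor affects neither the trajectories nor admissibility, and we do it without comment.

We now state the three deep results that we use. The first is due to Borman, Eliashberg and Murphy, and to Eliashberg in dimension three.

\begin{theorem}[\cite{BEM,El}]\label{thm:BEM}
{\rm(a)} An almost contact structure which is contact near a closed set $A$ is homotopic, relative to a neighbourhood of $A$, to a contact structure. If the complement of $A$ is non-empty, the latter can be chosen overtwisted there.

{\rm(b)} Let two contact structures on a compact connected manifold agree near the boundary and be overtwisted in the interior. If they are homotopic as almost contact structures relative to a neighbourhood of the boundary, then they are isotopic relative to a neighbourhood of the boundary.
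\end{theorem}

A non-degenerate $2$-form $\omega$ induces an almost contact structure on a cooriented hypersurface $V$, and homotopies of the latter lift to homotopies of $\omega$. Thus (a) and symplectization give the following statement.
\begin{quote}
$(*)$ Let $V$ be properly embedded. Suppose that $\omega=\d\lambda$ near a closed set $C$, with Liouville field positively transverse to $V$ along $V\cap C$. After a homotopy of $\omega$ fixed near $C$, the form $\lambda$ extends so that the same holds for $C\cup V$.
\end{quote}

\begin{theorem}[Eliashberg--Murphy \cite{EM}]\label{thm:EM}
{\rm(a)} Let $W$ be a compact connected $2n$-manifold with a non-degenerate $2$-form equal to $\d\lambda$ near $\p W$, the Liouville field being transverse to $\p W$. Suppose that some incoming and some outgoing boundary component are overtwisted. Then $W$ has a Liouville form with the same orientation, the same incoming and outgoing components, and the same contact structure on $\p W$.

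{\rm(b)} Let $Y$ be a gradient-like field for a Morse function on an oriented $2n$-manifold. Let $H$ be a standard neighbourhood, bounded by two levels and by trajectories of $Y$, of a critical point of index different from $0$ and $2n$. Then there is a $1$-form near $H$ with positive differential whose Liouville field is a positive multiple of $Y$ near $\p H$.
\end{theorem}

Part (a) is contained in \cite[Theorem 1.1]{EM}. Part (b) is the sutured version for one handle, in the form stated in \cite[Section 3]{BM}.

\begin{theorem}[Thurston \cite{Th}, Haefliger \cite{Ha}]\label{thm:Th}
Let $\D$ be a distribution of codimension $q\ge2$ on a closed manifold which is homotopic to an integrable one. If $\D$ is integrable near a closed $q$-dimensional submanifold $Z$, then it is homotopic to an integrable distribution relative to a neighbourhood of $Z$.
\end{theorem}

Indeed, the first hypothesis gives a Haefliger structure with normal bundle $TM/\D$. The map $B\Gamma_q\to B\mathrm{GL}_q$ is $(q+1)$-connected \cite{Ha}, so this structure can be homotoped to agree with the given foliation on a tubular neighbourhood of $Z$. The relative form of the main theorem of \cite{Th} then applies.

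\section{Folded forms with short trajectories}\label{sec:folded}

In this section there is one leaf and $\eta=0$. We use a variant of folded symplectic forms with folds of contact type, see \cite{CGW,Ba}.

A {\bf folded form} on a compact oriented $2n$-manifold $W$ is a $1$-form $\lambda$ together with a compact smooth domain $W_-$ in the interior of $W$, such that $\lambda$ restricts to a contact form on the {\bf fold} $\Sigma=\p W_-$. We reverse the orientation on $W_-$. The trajectories then run towards each component of $\Sigma$ from both sides, or away from it on both sides. They stop when they reach $\Sigma$. The folded form is {\bf admissible} if $\d\lambda$ is positive, for the modified orientation, at all recurrent points. It is {\bf balanced} if $\chi(W_-)=0$.

Choose a collar $\Sigma\times[-1,1]$ whose segments are made of trajectories, with coordinate $s$. Let $b(s)\ge0$ be supported in $(-1,1)$, with $b(0)=1$. Let $e$ be the unit vector of the second summand of $TW\oplus\Rr$. We define a hyperplane field $\E\subset TW\oplus\Rr$ to be $TW$ outside the collar, and
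\begin{equation}\label{eq:E}
\E=T\Sigma\oplus\Rr\,(\pm s\,\p_s+b(s)\,e)
\end{equation}
inside it. The sign is chosen on each component so that $\pm s\,\p_s$ points along the trajectories. The modified orientation extends to an orientation of $\E$. An admissible folded form has associated positive $2$-forms on $\E$, as in Section \ref{sec:setting}.

\begin{lemma}\label{lem:degree}
If $W$ is a ball and $\chi(W_-)=0$, then $\E$ is homotopic to $TW$ through oriented hyperplane fields, relative to the boundary.
\end{lemma}

\begin{proof}
The unit normal of $\E$ is a map $W/\p W\to S^{2n}$. It takes $W_-$ to one hemisphere and the complement to the other, and along $\Sigma$ it is normal to $\Sigma$ in $W$. Up to sign, its degree is the index sum of a vector field on $W_-$ transverse to the boundary. The components of $\Sigma$ have odd dimension, so this sum is $\chi(W_-)$.
\end{proof}

Folds remove the overtwistedness hypotheses from Theorem \ref{thm:EM}(a).

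\begin{lemma}\label{lem:fill}
Let $W$ be compact and connected, with a positive $2$-form $\omega$ equal to $\d\lambda$ near $\p W$, the Liouville field being transverse to $\p W$. Then $\lambda$ extends from a neighbourhood of $\p W$ to a balanced admissible folded form. We can arrange that a given incoming boundary component is joined to a given outgoing one by a trajectory.
\end{lemma}

\begin{proof}
By a \emph{block} we mean a ball $K$ with an admissible folded form which restricts to an overtwisted contact form on $\p K$. It is a \emph{source} or a \emph{sink} according as the trajectories leave or enter through $\p K$. Put $\nu(K)=\chi(K_-)$. We obtain a new block $K^*$ by attaching a collar to $\p K$, reversing the ambient orientation, and taking the closure of $K\setminus K_-$ as the negative part. The trajectories in $K$ do not change and $\p K$ becomes a fold. This operation exchanges sources and sinks, and $\nu(K^*)=1-\nu(K)$.

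Here is a first block. The boundary of the Liouville domain $W_1=D^*S^{n-1}\times D^2$ is the open book with page $D^*S^{n-1}$ and trivial monodromy. Contact $(+1)$-surgery on the zero section of a page changes the monodromy to a negative Dehn twist. The result is a negative stabilization of the standard sphere, so it is overtwisted (by \cite[Theorem 1.1]{CMP}, and classically for $n=2$). Undoing the surgery gives a Weinstein cobordism $W_2$ from this manifold to $\p W_1$, with one $n$-handle whose belt sphere is that zero section. Glue $W_1$ and $W_2$ along $\p W_1$, with $W_1$ as the negative part. The union is a ball, because the dual $n$-handle cancels the $(n-1)$-handle of $W_1$. It is a sink. Applying $*$ we get a source $K$ with $\nu(K)=\chi(W_2)=(-1)^n$.

Next, place $k\ge1$ disjoint copies of $K$ in a larger ball. The resulting bundle $\E$ is trivial, so it has a positive $2$-form. Each copy is contractible, so we can homotope this form to agree on the copies with associated forms, of symplectization type near their boundaries. By Theorem \ref{thm:BEM}(a) we can also make the outer boundary outgoing and overtwisted. Theorem \ref{thm:EM}(a), applied to the complement of the copies, gives a source $L_k$ with $\nu(L_k)=k(-1)^n$.

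Take $k=2+(-1)^n$. Place two copies of $K$ and one copy of $L_k^*$ in a ball inside $W$. The sum of their invariants is
\[
2(-1)^n+1-k(-1)^n=0 .
\]
By Lemma \ref{lem:degree} we can carry $\omega$ to a positive form on $\E$ without changing it near $\p W$. As before, we make it agree with associated forms on the three blocks. Their complement $W'$ has overtwisted incoming and outgoing boundary components. Theorem \ref{thm:EM}(a) gives a Liouville form $\mu$ on $W'$, and gluing gives the extension.

For the last claim we modify $\mu$ before gluing. Join the two components by an embedded arc $\gamma$ in $W'$ which is a Liouville trajectory near its ends. By making $\gamma$ wind in a Darboux chart we arrange that $\int_\gamma\mu=0$. The field of covectors $\iota_{\dot\gamma}\d\mu-\mu$ along $\gamma$ vanishes near the ends and has integral zero. It is therefore the restriction of $\d h$, for a function $h$ supported in the interior of $W'$. Then $\gamma$ is a trajectory of the Liouville form $\mu+\d h$.
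\end{proof}

\begin{lemma}\label{lem:change}
Let $\zeta_0,\zeta_1$ be contact structures on a compact $(2n-1)$-manifold $V$ which agree near $\p V$ and are homotopic as almost contact structures relative to a neighbourhood of $\p V$. Then $V\times[0,1]$ has a balanced admissible folded form which near the boundary has trajectories along $\p_t$, and which induces $\zeta_i$ on $V\times\{i\}$.
\end{lemma}

\begin{proof}
If $\zeta_0$ and $\zeta_1$ are isotopic relative to the boundary, the trace of the isotopy gives such a form, with no folds and no recurrent points.

Next we treat one special pair on $V=D$. Embed $D$ in the standard sphere $S=S^{2n-1}$. The complement of a point in $S$ is the standard $\Rr^{2n-1}$. So there is a Darboux ball $D'\subset S$ whose interior contains the closure of $S\setminus D$. By Theorem \ref{thm:BEM}(a) there is an overtwisted structure $\zeta$ on $S$ which is standard near $D'$ and formally standard relative to $D'$. Apply Lemma \ref{lem:fill} to $S\times[0,1]$, with the standard structure at one end and $\zeta$ at the other, in either order, and with a trajectory joining the ends.

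The nearby trajectories form a tube $D'\times[0,1]\to S\times[0,1]$, disjoint from the negative part, on which the form is a multiple of the standard contact form of $D'$. Any two parametrized Darboux balls in a connected contact manifold are contact isotopic \cite[Section 2.6]{Ge}. After adding traces of contact isotopies, we may thus assume that the tube is the inclusion near its ends. Since $2n\ge4$, its core is isotopic to a vertical arc relative to the ends. By uniqueness of tubular neighbourhoods, the tube is isotopic to the inclusion twisted by a loop in $\mathrm{SO}(2n-1)$, and this loop extends to rotations of $S$. Hence a diffeomorphism of $S\times[0,1]$, fixed near the boundary, turns the tube into the inclusion. Restricting to $D\times[0,1]$ proves the lemma for the standard structure and $\zeta|_D$, in both orders.

In general we may assume $V$ connected. Let $\zeta_i'$ be obtained from $\zeta_i$ by putting $\zeta|_D$ in a Darboux ball. By Theorem \ref{thm:BEM}(b), $\zeta_0'$ and $\zeta_1'$ are isotopic. We stack the forms for the pairs $(\zeta_0,\zeta_0')$, $(\zeta_0',\zeta_1')$ and $(\zeta_1',\zeta_1)$.
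\end{proof}

We now allow cobordisms with sides. The proof follows the scheme of \cite[Section 3]{BM}.

\begin{lemma}\label{lem:sides}
Let $W$ be a compact manifold with corners, whose boundary consists of a bottom, a top and a side. Let $\omega$ be a positive $2$-form equal to $\d\lambda$ near $\p W$. Suppose that the Liouville field enters through the bottom and leaves through the top, and that the side is a union of trajectories from bottom to top. Then $\lambda$ extends from a neighbourhood of $\p W$ to a balanced admissible folded form.
\end{lemma}

\begin{proof}
Extend the Liouville field to a gradient-like field $Y$ for a Morse function $W\to[0,1]$ with distinct critical values, for which the bottom and the top are the levels $0$ and $1$. Enclose each critical point in a thin slab between two regular levels. The slab is the union of a standard neighbourhood $H$ of the point and a product.

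If the point is not an extremum, put on $H$ the form of Theorem \ref{thm:EM}(b). As $H$ is contractible, we can homotope $\omega$ to equal its differential near $H$. If the point is an extremum, apply $(*)$ to the sphere $\p H$, cooriented by $Y$, and fill $H$ by Lemma \ref{lem:fill}.

On the bottom of the product part of the slab, a contact structure is now given near the boundary. Extend it by Theorem \ref{thm:BEM}(a), in the relative class determined by $\omega$, and transport it along $Y$. This defines a balanced admissible folded form on the slab. On both boundary levels it induces contact structures in the class determined by $\omega$, relative to the side of $W$. So Lemma \ref{lem:change} fills the products which remain between the slabs, the bottom and the top. Trajectories cross the boundary levels of these pieces only upwards, so every recurrent point is a recurrent point of one piece.
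\end{proof}

The lemma gives no control on the trajectories inside $W$. We gain control by applying it to many small pieces, arranged in a bounded number of layers.

\begin{proposition}\label{prop:short}
For every $\sigma>0$ there is a balanced admissible folded form on $Q$, equal to $\alpha$ near $\p Q$, with the following property. If the trajectory from $(w,0)$ reaches a point $(w',1)$, then $|w|>1/2$ and $|w-w'|<\sigma$.
\end{proposition}

\begin{proof}
Assume $\sigma<1/4$ and replace $[0,1]$ by $[-1,2]$. Let $G:D\to[0,1]$ vanish near $\p D$ and equal $1$ for $|w|\le3/4$. We will change the form $e^t\alpha$ only in the lens $\{0<t<G(w)\}$, so that the part of any trajectory inside the lens has diameter less than $\sigma$. This implies the proposition.

\emph{The layers.} Put $N=2^{2n}$. Choose functions $\psi_1,\dots,\psi_N$ with values in $[0,1]$ such that the sets $\{\psi_j=1\}$ cover the box, and each $\psi_j$ is supported in a disjoint union of closed cubes of diameter less than $\sigma/N$. Put $h_0=t$, $h=t-G(w)$ and
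\[
h_j=\frac{(1-\psi_j)\,h_{j-1}+c_j\psi_j\,h}{(1-\psi_j)+c_j\psi_j},\qquad c_j>0 .
\]
Then $h_0\ge h_1\ge\dots\ge h_N=h$. We choose the constants $c_j$ successively so that $0$ is a regular value of $h_j$. This is possible for the following reason. At a zero of $h_j$ where $\psi_j\in\{0,1\}$ or $h=0$, the $1$-jet of $h_j$ is that of $h_{j-1}$ or of $h$. The other zeros form the level $c_j$ of the function $-(1-\psi_j)h_{j-1}/(\psi_jh)$, and Sard's theorem applies.

The domains $M_j=\{h_j\le0\}$ increase from $\{t\le0\}$ to $\{t\le G\}$, and $M_j\setminus M_{j-1}$ lies in the support of $\psi_j$. Since they are nested, their boundaries $V_j=\{h_j=0\}$ are tangent, with the same coorientation, wherever they meet.

Start with $\lambda=e^t\alpha$ near the complement of the lens and with $\omega=\d(e^t\alpha)$ everywhere. Apply $(*)$ to $V_1,\dots,V_{N-1}$ in turn. Its transversality hypothesis holds because of the tangency. We obtain $\omega=\d\lambda$ near all the $V_j$, with a Liouville field pointing out of each $M_j$.

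\emph{Filling the layers.} Near $V_{j-1}\cap V_j$, the Liouville flow presents $V_j$ as the graph of a function $g\ge0$ on $V_{j-1}$. Take a small positive regular value $g_0$ of $g$. Delete from the closure of $M_j\setminus M_{j-1}$ the segments lying over $\{g<g_0\}$, on which $\lambda$ is already defined. What remains satisfies the hypotheses of Lemma \ref{lem:sides}, and we extend $\lambda$ over it by that lemma.

A trajectory which leaves $M_j$ never returns to it. So the resulting balanced folded form is admissible, and a trajectory meets each of the $N$ sets $M_j\setminus M_{j-1}$ in a connected set. Each of these connected sets has diameter less than $\sigma/N$.
\end{proof}

\section{A plug}\label{sec:plug}

The folded form of Proposition \ref{prop:short} cannot be deformed to $\alpha$ as the leaf varies, and it has folds. We deal with both problems by placing a copy of it at every point of a closed transversal. The transversal is created inside a standard box, and here we need $q\ge2$.

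We use the following observation twice. Let $(\Sigma,\alpha_\Sigma)$ be a closed contact manifold and $v$ a nowhere zero vector field on a manifold $R$. Foliate $\Sigma\times R$ by the products of $\Sigma$ with the orbits of $v$, and let $\lambda$ be a positive multiple of $\alpha_\Sigma$. We orient the leaves so that $X$ points along $v$.
\begin{quote}
$(**)$ Every $1$-form $\theta$ on $R$ is leafwise closed. If $\theta(v)>0$ on a compact set and $\eta=-C\theta$ with $C$ large, then $\d_\eta\lambda$ is positive over that set.
\end{quote}
The second statement follows from \eqref{eq:basic}.

\begin{proposition}\label{prop:plug}
Let $q\ge2$ and $\sigma>0$. There is an oriented codimension-$q$ foliation of $Q\times\Delta$ with an admissible pair $(\eta,\lambda)$ such that:
\begin{enumerate}
\item[(P1)] near the boundary the plaques are $Q\times\{y\}$, $\eta=0$ and $\lambda=\alpha$;
\item[(P2)] the tangent distribution, with a form associated with $\lambda$, is homotopic relative to the boundary to $TQ$ with a form associated with $\alpha$;
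\item[(P3)] if a trajectory enters at $(w,0,y)$ and later leaves the box, then it leaves at $(w',1,y)$ with $|w-w'|<\sigma$, and $\max(|w|,|y|)>1/2$;
\item[(P4)] on the union of the leaves which meet the boundary, $\eta=\d\varphi$ for a smooth function $\varphi$ vanishing near the boundary.
\end{enumerate}
\end{proposition}

\begin{proof}
We work in $D\times[0,2]\times\Delta$, starting from the product foliation and the form $\alpha$, and reparametrize the interval at the end.

\emph{Step 1: a source.} Let $\lambda_0$ be the radial Liouville form on $\Cc^n$ and $z^0=(1,0,\dots,0)$. Choose a small $c<\min(\sigma/2,1/2)$. Identify a flow box around $z^0$ with $\delta_cD\times[0,1]$, so that $\lambda_0$ is a multiple of $\alpha$ and the real $z_1$-axis is $\{w=0\}$. Let $\rho$ be a cut-off function in this box, equal to $1$ near $z^0$. Let $\kappa$ be a cut-off function in $\Delta$, equal to $1$ on an open disc $\Delta_0$. On the plaque over $y$ replace $\lambda_0$ by the Liouville form
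\[
\lambda_0-\tfrac12\,\d\big(\kappa(y)\,\rho\,\operatorname{Im}z_1\big).
\]
On the real $z_1$-axis its Liouville field is $\frac12(x_1-\kappa\rho)\,\p_{x_1}$. For $y\in\Delta_0$ the form does not depend on $y$, it is radial in a ball centred at $z^0$, and the axis is a trajectory from $z^0$ to the point $(0,2)$ of the top face.

\emph{Step 2: a closed transversal.} In this ball take a spherical shell $S^{2n-1}\times[-2,2]$, with outward coordinate $r$. Since $q\ge2$, we can embed $S^1\times\Rr^{q-1}$ in $\Delta_0$. Denote its coordinates by $(\vartheta,y')$. On $[-2,2]\times\Delta_0$ put
\[
v=(1-a)\,\p_r+a\,(\p_\vartheta+r\p_r+y'\cdot\p_{y'}),
\]
where $a$ is a cut-off function, compactly supported in $(-2,2)\times S^1\times\Rr^{q-1}$ and equal to $1$ near $\{r^2+|y'|^2\le1\}$. Foliate the family of shells by the products of $S^{2n-1}$ with the orbits of $v$. We keep the form $\lambda$, which is a multiple of the contact form of the sphere. The field $v$ is never a non-positive multiple of $\p_r$, so the new distribution is homotopic to the old one relative to the boundary.

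The field $v$ points outward along
\[
T=\{r^2+|y'|^2=1\}\cong S^1\times S^{q-1}.
\]
So each orbit crosses $T$ at most once, and the orbits through $T$ avoid the compact non-wandering set of $v$. By $(**)$ we get an admissible pair whose Lee form is supported over an arbitrarily small neighbourhood of that set. All recurrent points outside the shells lie where $\lambda$ is Liouville.

\emph{Step 3: a family of boxes along $T$.} The orbit of $v$ through a point of $T$ with $r=1$ reaches $r=2$. Hence a closed disc $T_1\subset T$ flows onto a disc in $\{2\}\times\Delta_0$. We identify the two discs, so that $T_1\subset\Delta_0$. For small $\epsilon$, the backward trajectories from $\delta_\epsilon D\times\{2\}$ reach the outer sphere of the shell. They define a Darboux ball $\iota:D\to S^{2n-1}$.

For $\tau\in T$ let $e_\tau:Q\to D\times[0,2]\times\Delta$ be a short flow box with bottom $\iota(D)\times\{\tau\}$. For $\tau\in T_1$ it is the beginning of a tube of trajectories which ends with $\delta_\epsilon D\times[1,2]\times\{\tau\}$. Choose concentric discs $T_3\subset T_2\subset T_1$ and modify the family as follows. As $\tau$ goes from $\p T_1$ to $\p T_2$, slide the box along its tube to this final position. As $\tau$ goes from $\p T_2$ to $\p T_3$, widen it through the boxes $\delta_{c'}D\times[1,2]\times\{\tau\}$, $\epsilon\le c'\le1$. For $\tau\in T_3$ it is the whole of $D\times[1,2]\times\{\tau\}$.

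The boxes are disjoint and form an embedding $e:Q\times T\to D\times[0,2]\times\Delta$. Each $Q\times\{\tau\}$ lies in a leaf, and $e^*\lambda$ is a multiple of $\alpha$. A trajectory which leaves the image of $e$ does not return to it. By Step 2 we may assume that $\eta=0$ near this image.

\emph{Step 4: inserting the folded form.} Put the folded form of Proposition \ref{prop:short} on every $Q\times\{\tau\}$. Let $\Sigma\times[-1,1]$ be the collar of its fold. On $\Sigma\times[-1,1]\times T$ replace the foliation by the products of $\Sigma$ with the orbits of
\[
\pm s\,\p_s+b(s)\,\p_\vartheta ,
\]
with the signs of \eqref{eq:E}. On $Q\times T$ the new tangent distribution is $\E$, with $\p_\vartheta$ in the role of the extra direction. In particular it is oriented. By Lemma \ref{lem:degree} it is homotopic to the previous distribution relative to $\p Q\times T$.

The recurrent points in the collar lie in $\{s=0\}$. By $(**)$, adding $-Cb(s)\,\d\vartheta$ to the Lee form makes $\d_\eta\lambda$ positive there. Trajectories only enter, or only leave, each component of the collar. So any other recurrent point is a recurrent point of the folded form, or of the structure of Step 2. The new pair is therefore admissible.

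Consider a trajectory entering at $(w,0,y)$. It cannot enter the repelling ball around $z^0$, nor the tubes of trajectories coming from $T$. If it enters the collar of a fold, it stays there. Suppose that it reaches the top. Then $y$ is constant along it. Below $t=1$ the coordinate $w$ can only change inside $\delta_cD$, and above $t=1$ it changes by less than $\sigma$. The total displacement is less than $2\sigma$. Moreover, by Proposition \ref{prop:short} we cannot have both $|w|\le1/2$ and $y\in T_3$.

A leaf which meets the boundary is diffeomorphic to a connected open subset of $Q$ containing $\p Q$. On it, $\eta$ is supported in products of closed hypersurfaces with intervals, and is pulled back from the intervals. A closed hypersurface in a ball separates, so $\eta$ has no periods on this leaf. Integrating $\eta$ along paths from the boundary gives $\varphi$. It is smooth because a path can be moved to nearby leaves. This proves (P4).

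\emph{Step 5: the homotopy class.} We have seen that the distribution is homotopic to $TQ$ relative to the boundary. Carry an associated form along this homotopy. Trivialize $TQ$ so that the form $\d\alpha+\d t\wedge\alpha$ is constant. We obtain an element of $\pi_{2n+q}$ of the space of positive $2$-forms on $\Rr^{2n}$. Reflecting the whole construction in a hyperplane of $\Delta$ reverses the orientation of the source and acts trivially on $TQ$. So it changes the sign of this element.

Now rescale the construction into one half of $\Delta$ and put its mirror image in the other half. The result satisfies (P2). Finally, apply a compactly supported isotopy of $\Delta$ which expands a copy of $T_3$ until it contains $\{|y|\le1/2\}$. This gives (P3), with $2\sigma$ in place of $\sigma$, and preserves the other properties.
\end{proof}

\section{$h$-principle for conformal symplectic foliations}\label{sec:h}

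A leafwise $1$-form must have zeros if the Euler class of the foliation does not vanish. We first put them in a controlled form.

\begin{lemma}\label{lem:zeros}
In the setting of Theorem \ref{thm:fol}, the pair $(T\F_0,\omega_0)$ is homotopic to a pair $(T\F,\omega)$, where $\F$ is a foliation and $\omega$ is associated with a leafwise $1$-form $\lambda$ with the following properties. The zero set $Z$ of the characteristic field $X$ is a closed submanifold, $\d\lambda$ is positive near $Z$, and there is a function $L$ on $M$ with $X(L)>0$ on a punctured neighbourhood of $Z$.
\end{lemma}

\begin{proof}
Give $\D=T\F_0$ a Hermitian structure compatible with $\omega_0$. Let $Z$ be the zero set of a section $s_0$ of $\D$ transverse to zero, so that $\dim Z=q$. Identify a neighbourhood of $Z$ with a disc bundle in $\D|_Z$, so that $s_0$ is the tautological section.

\emph{A model near $Z$.} In each component of $Z$ choose a disc $U$. Away from these discs we foliate by the fibres and use the radial Liouville form. Over $U$ take unitary fibre coordinates $(r+ip,z')\in\Cc\times\Cc^{n-1}$.

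Let $g\le1$ be a function on $U$, equal to $1$ near $\p U$, with $0$ as a regular value. Let $\beta\ge0$ be a function on $\Rr$ with $\beta(0)=1$, supported in a short interval of regular values of $g$. Let $u$ be a vector field on $U$ with $u(g)=1$ on the support of $\beta(g)$. Then
\[
v=g\,\p_r+\beta(g)\,u
\]
is a nowhere zero vector field on $U\times\Rr$. We foliate by the products of its orbits with the $(p,z')$-space. Let $\theta$ be the leafwise closed $1$-form dual to $v$ in this product, and put
\[
\omega=\theta\wedge\d p+\omega_{\Cc^{n-1}},\qquad
Y=\tfrac12\,r\,v+(1-\tfrac12g)\,p\,\p_p+\tfrac12\,z'\cdot\p_{z'} .
\]
Since $v(r)=g$, the form $\lambda=\iota_Y\omega$ satisfies $\d\lambda=\omega$. Near $\p U$ this is the radial model, and $Y$ vanishes exactly on $Z$. For the function
\[
L=C\,(gr^2+p^2+|z'|^2)+rg\beta(g)-\tfrac13g^3
\]
we compute, using $v(g)=\beta$,
\[
Y(L)=\tfrac12r^2\big(2Cg^2+\beta(\beta+g\beta')+C\beta r\big)+C(2-g)p^2+C|z'|^2 .
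\]
The term $\beta(\beta+g\beta')$ equals $1$ where $g=0$. So for large $C$ we have $Y(L)>0$ on a punctured neighbourhood of $Z$. Outside the discs we extend $L$ as $C|\cdot|^2-\frac13$.

\emph{The choice of $g$.} The model comes with a monomorphism $j_g:\D\to TM$ near $Z$, which is a symplectic isomorphism onto the tangent bundle of the model foliation. It sends $\p_r$ to $v$ and is the identity on the other fibre directions. We compare it with the inclusion $i:\D\to TM$.

The Stiefel manifold of $2n$-frames in $\Rr^{2n+q}$ is $(q-1)$-connected, and its $q$-th homotopy group is generated by the sphere obtained by moving one vector. So we may homotope $i|_Z$ to agree with $j_1$ outside the discs, and on each disc the two then differ by a multiple of this generator. For $j_g$ and $j_1$ the multiple is the degree of $v/|v|:U/\p U\to S^q$. By the Poincar\'e--Hopf theorem this degree is $\pm\chi(\{g\le0\})$. Since $q\ge2$, it can be any integer. We can therefore choose $g$ so that $j_g$ and $i$ are homotopic near $Z$.

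Extend this homotopy to $M$ and apply Theorem \ref{thm:Th}, carrying $\omega_0$ and $s_0$ along. We get a foliation $\F$ with a non-degenerate form $\omega$ which equals the model near $Z$. The segment from $j_g(s_0)$ to $Y$ avoids zero off $Z$. So $Y$ extends to a section of $T\F$ with no other zeros.

\emph{Extension of $\lambda$.} On $M\setminus Z$ the pair $(\iota_Y\omega,\omega)$ is a formal solution of the open relation $\lambda\wedge(\d\lambda)^{n-1}\neq0$, and it is holonomic near $Z$. This relation is ample, as McDuff \cite{McD} observed for a single leaf. Here is the verification.

In the principal subspace given by a covector with leafwise part $\tau$, the differential varies as $\omega'+\tau\wedge\gamma$, where $\gamma$ is an arbitrary leafwise covector. The complement of the relation is the zero set of an affine map with linear part
\[
\gamma\longmapsto(n-1)\,\lambda\wedge\tau\wedge\gamma\wedge(\omega')^{n-2}.
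\]
This map is zero if $\lambda\wedge\tau=0$. Otherwise its rank is that of the skew pairing $(\gamma,\gamma')\mapsto\gamma\wedge\gamma'\wedge(\omega')^{n-2}$ of covectors on $\ker\lambda\cap\ker\tau$, and so it is even. Hence the complement of the relation is never a hyperplane.

By relative convex integration \cite{Gr,EMi}, the formal solution is homotopic to a genuine solution $\lambda$, through formal solutions $(\lambda_t,\omega_t)$ fixed near $Z$. By convexity there are $1$-forms $\theta_t$, vanishing near $Z$ and for $t=0$, such that $\omega_t+\theta_t\wedge\lambda_t$ is positive. This path joins $\omega$ to a form associated with $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fol}]
Take $\F$, $\lambda$, $Z$ and $L$ from Lemma \ref{lem:zeros}. Choose compact neighbourhoods $N\subset\operatorname{int}N'$ of $Z$ such that $X(L)>0$ on $N'\setminus Z$. Let $K$ be the closure of $M\setminus N$. The \emph{core} of a standard box is the subset $\{|w|,|y|<1/2\}$ of its bottom face.

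\emph{The boxes.} We claim that there are finitely many disjoint, arbitrarily small standard boxes in $M\setminus Z$ such that the forward trajectory of every point of $K$ meets a core at a positive time.

Cover $K$ by finitely many compact sets, each contained in the interior of the lower half of a standard box, and treat these sets in turn. The transverse discs chosen so far meet each vertical segment of the current box in a finite set. So on each vertical segment through the current compact set we can centre a small horizontal disc, of standard type $D\times\Delta$, which lies in the upper half and misses the earlier discs. Finitely many of their cores meet all these segments. We make the corresponding discs disjoint by perturbing their heights. At the end we thicken all the discs slightly along the flow. This proves the claim.

By compactness, a core is always met at a time less than some $\tau_0$. We take the boxes so small that those which meet $N$ lie in $N'$.

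Now replace each box by the plug of Proposition \ref{prop:plug}, with a small $\sigma$. We obtain a foliation $\F_1$ and a pair $(\eta,\lambda_1)$. By (P2), the distribution $T\F_1$ with an associated form is homotopic to $(T\F_0,\omega_0)$.

\emph{The new pair is admissible.} By (P3), a passage through a plug has the same end points as an old passage followed by a jump of size less than $\sigma$. For small $\sigma$ this has two consequences.

First, a new trajectory which starts in $K$, outside the boxes, eventually stays in one plug. Otherwise there would be such trajectories, for a sequence $\sigma\to0$, which leave every plug they enter. Replace their passages by old passages and jumps. The number of jumps before time $\tau_0$ is bounded, so a subsequence converges to an old trajectory starting in $K$. That trajectory crosses a core transversely. So do the approximating trajectories, contradicting (P3).

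Second, $L$ is larger at the exit than at the entrance of each passage through a plug contained in $N'$. Indeed, the increase of $L$ along the old passages has a positive lower bound.

Let $x$ be a recurrent point. If its forward trajectory lies in one plug, or if $x\in Z$, then $\d_\eta\lambda_1$ is positive at $x$. Otherwise we may move $x$ along its trajectory and assume that it lies outside the boxes and outside $Z$. Being recurrent, its trajectory leaves every plug it enters. By the first consequence it stays in $N$ whenever it is outside the boxes, and so it crosses only plugs contained in $N'$. By the second, $L$ is strictly increasing along the part of the trajectory outside the boxes. This contradicts recurrence.

\emph{Conclusion.} By Lemma \ref{lem:rescale}, some form $\d_\eta(e^u\lambda_1)$ is conformal symplectic on $\F_1$, and it lies in the required homotopy class. Represent $\xi$ by a closed $2$-form $\gamma$ on $M$ which vanishes near the boxes. This is possible because they are disjoint balls. Then $\eta\wedge\gamma=0$, so for large $C$
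\[
\omega_1=C\,\d_\eta(e^u\lambda_1)+\gamma|_{T\F_1}
\]
is conformal symplectic with Lee form $\eta$, and lies in the same homotopy class. Extend $e^u\lambda_1$ to a $1$-form $\widetilde\lambda$ on $M$. Outside the boxes, $\omega_1$ is the restriction of the closed form $C\,\d\widetilde\lambda+\gamma$, where now $\d$ is the differential of $M$.

Let $\Lambda$ be the compact set formed by the leaves contained in the interiors of the boxes. By (P4), $\eta=\d\varphi$ on $M\setminus\Lambda$, so $e^{-\varphi}\omega_1$ is leafwise closed there. Finally, since $M$ is connected, an isotopy carries all the boxes into $B$. This gives (i) and (ii).
\end{proof}

\begin{remark}\label{rem:local}
If $T\F_0$ has a nowhere zero section, we can take $Z=\emptyset$ and $\F=\F_0$. Omitting the final isotopy, we then get a conformal symplectic foliation which differs from $\F_0$ only in finitely many disjoint balls of arbitrarily small diameter.
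\end{remark}

\section{Obstructions to integrability}\label{sec:obstr}

A regular bivector $\pi$ is the same as a distribution $\D=\im\pi^\sharp$ with a non-degenerate $2$-form $\omega$. Under this correspondence, regular Jacobi structures $(\pi,E)$ are the conformal symplectic foliations, and $E$ is, up to sign, the image of the Lee form under $\pi^\sharp$ (see \cite{Ki,DM}).

\begin{proof}[Proof of Theorem \ref{thm:main}]
The image of the bivector of a regular Jacobi structure is integrable, so the condition is necessary. Conversely, a homotopy from $\im\pi_0^\sharp$ to an integrable distribution is covered by bundle isomorphisms, which carry the $2$-form along. So we may assume that $\pi_0$ is given by a foliation with a non-degenerate leafwise $2$-form. If the rank is at most two, $\pi_0$ is then Poisson. Otherwise we apply Theorem \ref{thm:fol}. By (i) the Lee form, and hence $E$, is supported in the given ball.
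\end{proof}

\begin{proof}[Proof of the Corollary]
A trivial bundle is the normal bundle of a Haefliger structure. By \cite{Th}, a distribution of codimension at least two with trivial normal bundle is therefore homotopic to an integrable one, and Theorem \ref{thm:main} applies to each component. On a parallelizable manifold we use the span of $2n$ fields of a frame. On a connected almost complex manifold with zero Euler characteristic we use a complex complement of the complex line spanned by a nowhere zero vector field.
\end{proof}

\section{An Example}\label{sec:example}

Let $M=S^6\times T^q$, with $q\ge2$, be foliated by the spheres. An almost complex structure on $S^6$ gives a non-degenerate leafwise $2$-form. This foliation has no leafwise conformal symplectic form. On a simply connected leaf such a form could be rescaled to a symplectic one, whereas $H^2(S^6;\Rr)=0$. By Theorem \ref{thm:fol}, the corresponding bivector is nevertheless homotopic to that of a regular Jacobi structure. So, as in \cite{FF}, the $h$-principle requires that the foliation be allowed to move.

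The hypothesis on the image cannot be dropped either. The holomorphic contact distribution on $\Cc P^{2k-1}$ has real codimension two, and a Hermitian metric gives it a non-degenerate $2$-form. For $k\ge3$, Bott's vanishing theorem shows that it is not homotopic to an integrable distribution \cite[Section 5]{FF}. It therefore defines a regular bivector of corank two on a closed manifold which is not homotopic to the bivector of any regular Jacobi structure.

\end{document}
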